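\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Brunet-Derrida law for pattern-forming and chaotic fronts with cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine how a cut-off at amplitude $\eps$ affects pulled fronts in advection-reaction-diffusion equations of arbitrary even order, without a comparison principle. For an open and dense set of steep initial data, we prove that the speed is reduced by $\pi^2\lambda\Re D/(\ln\eps)^2$, where $\lambda$ and $D$ are read off from the linear dispersion relation. The error is of the optimal order $|\ln\eps|^{-3}$. We also find the shift in the frequency of the front and the shape of its leading edge, and we show that all other solutions are slower by a definite amount. No travelling front is assumed to exist, and the wake may be chaotic. The results apply to the supercritical Swift-Hohenberg and cubic complex Ginzburg-Landau equations for all parameter values. The proof reduces the dynamics, by energy estimates, to a Dirichlet problem between the wake and the cut-off.
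\end{abstract}

\section{Introduction}

A front that invades an unstable state is called pulled if it travels at the spreading speed of the linearised equation. Such fronts are very sensitive to the dynamics at small amplitude. Brunet and Derrida \cite{BD} modelled a finite number $1/\eps$ of particles by switching off the reaction below the threshold $\eps$. For the Fisher equation, they found by matched asymptotics that the speed drops from $2$ to $2-\pi^2/(\ln\eps)^2$. As their argument uses little more than the dispersion relation, the law is expected to be universal among pulled fronts; see the review \cite{vS}.

For scalar second-order equations, the law was proven by Dumortier, Popovi\'c, and Kaper \cite{DPK} via geometric desingularisation, and by Benguria, Depassier, and Loss \cite{BDL} via a variational principle. Stochastic counterparts are due to B\'erard and Gou\'er\'e \cite{BG} and to Mueller, Mytnik, and Quastel \cite{MMQ}. Popovi\'c, Ptashnyk, and Sattar included nonlinear advection, with the following result; here, $H$ is the Heaviside function.

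\begin{thm}\cite[Theorem~2]{PPS}\label{thm:PPS}
For $k>0$ and small $\eps>0$, the equation $u_t+kuu_xH(u-\eps)=u_{xx}+u(1-u)H(u-\eps)$ has a unique critical travelling front from $1$ to $0$. To leading order, the cut-off reduces its speed by $\pi^2/(\ln\eps)^2$ if $k<2$, by $\pi^2/[4(\ln\eps)^2]$ if $k=2$, and by a multiple of $\eps^{1-4/k^2}$ if $k>2$.
\end{thm}

These works rely on a phase plane or on an order structure. Most pulled fronts of physical interest have neither \cite{vS,AHS}. In the Swift-Hohenberg equation, the front lays down a pattern \cite{DL}, while in the complex Ginzburg-Landau equation, it may be followed by spatio-temporal chaos, with no coherent front to perturb from. Without a cut-off, upper bounds on the speed in these equations were proven in \cite{CE,ESS}, and the relaxation of the leading edge was derived formally in \cite{SSES,ESS}. Selection theorems are available for rigidly propagating pulled fronts \cite{AS} and for pushed pattern-forming fronts \cite{ACR}. We are not aware of any proof of the Brunet-Derrida law for an equation of this type.

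\medskip

In this article, we prove the law for equations of the form
\begin{equation}\label{eq:main}
\frac{\partial u}{\partial t}+h(u)\frac{\partial u}{\partial x}\,\psi\Big(\frac{|u|}{\eps}\Big)=P(\partial_x)u+\big(\mu-g(u)\big)u\,\psi\Big(\frac{|u|}{\eps}\Big),\qquad x\in\R,\ t>0.
\end{equation}
Here, $u$ takes values in $\K=\R$ or $\K=\C$, and $\mu>0$. The polynomial $P$ has coefficients in $\K$ and degree $2m$, with leading coefficient satisfying $(-1)^m\Re p_{2m}<0$. The functions $g,h:\K\to\K$ are locally Lipschitz, with $g(0)=h(0)=0$, and $h\equiv0$ if $\K=\C$. The cut-off function $\psi:[0,\infty)\to[0,1]$ is non-decreasing, with $\psi(0^+)<1$ and $\psi\equiv1$ on $(1,\infty)$; Heaviside and linear cut-offs are included. For $\eps=0$, we set $\psi\equiv1$.

The advection term is understood as $\partial_xF_\eps(u)$, with $F_\eps(u)=\int_0^uh(z)\psi(|z|/\eps)\,dz$. A solution is a global mild solution that is bounded on finite time intervals. Where $\psi$ jumps, $\psi(|u|/\eps)$ may be any measurable selection between the one-sided limits. We do not need uniqueness, as our results hold for every solution. We make three assumptions.

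\begin{itemize}
\item[(H1)] \emph{Linear spreading speed.} There are $c_*,q_*,\omega_*\in\R$, $\lambda>0$, and $D\in\C$ with $\Re D>0$ such that $\Lambda(q):=P(iq-\lambda)+\mu+c_*(iq-\lambda)$ satisfies
\[
\Lambda(q_*+\kappa)=i\omega_*-D\kappa^2+\cO(\kappa^3)\qquad\text{and}\qquad\Re\Lambda(q)<0\quad\text{for }q\in\R\setminus\cQ,
\]
where $\cQ=\{q_*\}$ if $\K=\C$ and $\cQ=\{q_*,-q_*\}$ if $\K=\R$.
\item[(H2)] \emph{Boundedness.} There are $M_0,M>0$ such that, for $\eps\in[0,1]$ and $\|u_0\|_\infty<M_0$, a solution with initial datum $u_0$ exists, and every such solution satisfies $|u|\le M$.
\item[(H3)] \emph{Pulled propagation.} Set
\[
E(v)=-\frac1{2\pi}\int\Re\Lambda(q)\,|\hat v(q)|^2dq\qquad\text{and}\qquad W(u)=2\lambda\int_0^uzh(z)\,dz-\Re g(u)\,|u|^2.
\]
There is $\delta\in(0,1)$ such that $\int e^{2\lambda x}W(u)\,dx\le(1-\delta)E(e^{\lambda x}u)$ whenever $e^{\lambda x}u\in H^m(\R)$ and $|u|\le M+1$.
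\end{itemize}

Assumption (H3) holds trivially if $W\le0$, which is the analogue of the KPP condition. By Lemma~\ref{lem:outer} below, it also holds if $W(u)\le\nu_0|u|^3$, with $\nu_0$ small. It resembles the variational criterion for linear selection in \cite{LMN}.

We consider initial data in the set $\mathcal B$ of functions with $\|u_0\|_\infty<M_0$ for which the norm
\[
\|u_0\|_\infty+\|e^{\lambda x}u_0\|_{L^2}+\|(1+|x|)e^{\lambda x}u_0\|_{L^1}
\]
is finite, and we equip $\mathcal B$ with that norm. Compactly supported and step-like data are allowed. We write $\cR z=2\Re z$ if $\cQ$ has two elements, and $\cR z=z$ otherwise. Finally, we define
\[
L=\frac{|\ln\eps|}{\lambda},\qquad d(\xi)=\min\{|\xi|,|\xi-L|\},
\]
and
\begin{equation}\label{eq:shifts}
\Delta c=\frac{\pi^2\lambda\Re D}{(\ln\eps)^2},\qquad\Delta\omega=\frac{\pi^2\lambda\,(\lambda\Im D+q_*\Re D)}{(\ln\eps)^2}.
\end{equation}
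The following is our main result.

\begin{thm}\label{thm:main}
Assume (H1)--(H3). There are a constant $C$ and an open and dense set $\mathcal U\subset\mathcal B$, with $\mathcal U$ independent of $\psi$, such that the following holds for $u_0\in\mathcal U$ and $0<\eps<\eps_0(u_0)$. For every solution of \eqref{eq:main} with initial datum $u_0$, there are piecewise linear functions $X$ and $\varphi$ such that, for all sufficiently large $t$,
\begin{equation}\label{eq:law}
\big|\dot X(t)-(c_*-\Delta c)\big|+\big|\dot\varphi(t)-(\omega_*-\Delta\omega)\big|\le\frac{C}{|\ln\eps|^3}
\end{equation}
and, for all $\xi\in\R$,
\begin{equation}\label{eq:shape}
\Big|e^{\lambda\xi}u\big(t,X(t)+\xi\big)-\mathbf 1_{[0,L]}(\xi)\,\frac L\pi\sin\Big(\frac{\pi\xi}L\Big)\,\cR\big(e^{i(q_*\xi+\varphi(t))}\big)\Big|\le C\sqrt{1+d(\xi)}.
\end{equation}
Moreover, $\mathcal U$ contains all sufficiently small positive multiples of any $p\in\mathcal B$ with $\int p(x)e^{(\lambda-iq_*)x}dx\neq0$.
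\end{thm}

The function $X$ is the position of the front in the usual sense. Let $X_\theta(t)=\sup\{x:|u(t,x)|\ge\theta\}$.

\begin{cor}\label{cor:level}
There is $\theta_0>0$ such that, in Theorem~\ref{thm:main}, $X_\theta(t)=X(t)+\cO(1)$ for each fixed $\theta\in(0,\theta_0]$, while $X_\eps(t)=X(t)+L+\cO(1)$. These bounds hold for all large $t$, with constants independent of $\eps$ and $u_0$. In particular, both the lower and the upper limit of $X_\theta(t)/t$ equal $c_*-\Delta c+\cO(|\ln\eps|^{-3})$.
\end{cor}

Our second theorem concerns all initial data. It shows that no solution is faster than the above front, and that a gap separates that front from all slower solutions.

\begin{thm}\label{thm:gap}
Assume (H1)--(H3), let $1\le\beta<4$, and let $0<\eps<\eps_0(\beta)$. Then, every solution with $u_0\in\mathcal B$ either satisfies \eqref{eq:law} and \eqref{eq:shape}, or it satisfies $\limsup_{t\to\infty}X_\theta(t)/t\le c_*-\beta\Delta c$ for all $\theta>0$.
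\end{thm}

\begin{cor}\label{cor:examples}
Assumptions (H1)--(H3) hold, with $M_0$ arbitrary, for the following equations.
\begin{itemize}
\item[(i)] The Swift-Hohenberg equation $u_t=-(1+\partial_x^2)^2u+(\mu u-u^3)\psi$, for every $\mu>0$. Here, $\lambda^2=\frac1{12}(\sqrt{1+6\mu}-1)$, $q_*^2=1+3\lambda^2$, $c_*=8\lambda(1+4\lambda^2)$, and $\omega_*=8\lambda q_*^3$, with
\[
\Delta c=\frac{4\pi^2\lambda(1+3\lambda^2)}{(\ln\eps)^2}\qquad\text{and}\qquad\Delta\omega=\frac{4\pi^2\lambda q_*(1+6\lambda^2)}{(\ln\eps)^2}.
\]
The same is true after adding a Burgers term $kuu_x\psi$ and a quadratic term $\nu u^2\psi$, provided $|k|+|\nu|$ is small in dependence on $\mu$ and $M_0$.
\item[(ii)] The complex Ginzburg-Landau equation $u_t=(1+i\alpha)u_{xx}+[u-(1+i\alpha')|u|^2u]\psi$, for all $\alpha,\alpha'\in\R$. Here, $c_*=2\sqrt{1+\alpha^2}$ and $\omega_*=\alpha$, with
\[
\Delta c=\frac{\pi^2}{\sqrt{1+\alpha^2}\,(\ln\eps)^2}\qquad\text{and}\qquad\Delta\omega=\frac{2\pi^2\alpha}{(1+\alpha^2)(\ln\eps)^2}.
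\]
\item[(iii)] The extended Fisher-Kolmogorov equation $u_t=u_{xx}-\alpha u_{xxxx}+(u-u^3)\psi$, for all $\alpha>0$ with $\alpha\ne\frac1{12}$.
\end{itemize}
\end{cor}

\begin{remark}
Case (ii) includes the regime $1+\alpha\alpha'<0$, in which all plane waves are unstable. Whatever happens in the wake, the leading edge is coherent by \eqref{eq:shape}, and the wake affects the speed at order $|\ln\eps|^{-3}$ at most.
\end{remark}

\begin{remark}
No formula that is independent of $\psi$ can improve on the error in \eqref{eq:law}. Replacing $\psi(r)$ with $\psi(2r)$ amounts to halving $\eps$, which changes $\Delta c$ at order $|\ln\eps|^{-3}$.
\end{remark}

Our proof makes rigorous the picture in \cite{BD} of a Dirichlet problem on an interval of length $L$; the associated spectral gap was computed formally for the Fisher equation in \cite{KNS,PvS}. From \cite{CE,ESS}, we take the weighted $L^2$-norm in which the nonlinearity is dissipative. We also borrow Schonbek's splitting in frequency \cite{Sch}, as well as the idea of descending through scales from large-scale regularity theory \cite{AL}. Our key observation is that the rate of dissipation controls the solution at both ends of the interval, even though the nonlinear terms are not small there. Applied to the difference between the solution and a sine mode, that observation replaces the comparison principle.

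Section~\ref{sec:red} contains the reduction to a Dirichlet problem. In Section~\ref{sec:proof}, we show that the fundamental mode of that problem persists for all times and that it attracts generic data, which proves Theorems~\ref{thm:main} and~\ref{thm:gap}. Open questions are collected in Section~\ref{sec:disc}, and Corollary~\ref{cor:examples} is verified in Appendix~\ref{app}.

\section{Reduction to a Dirichlet problem}\label{sec:red}

Throughout, $\eps$ is small, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the inner product and the norm in $L^2(\R;\C)$. Unless stated otherwise, the positive constants $C$ and $c$ depend only on the equation and on the constants in (H1)--(H3).

\subsection{Weighted coordinates}

For $s\in\R$, we define the solution ``in the frame $s$" as
\[
v(t,\xi)=v^s(t,\xi)=e^{\lambda\xi}u(t,\xi+c_*t+s),\qquad\text{so that}\qquad v^{s+\sigma}(t,\xi)=e^{-\lambda\sigma}v^s(t,\xi+\sigma).
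\]
Let $\cL$ be the differential operator with symbol $\Lambda$, whence $E(v)=-\Re\langle\cL v,v\rangle$. In every frame,
\begin{equation}\label{eq:v}
v_t=\cL v+N,\qquad N=N_0-(\partial_\xi-\lambda)N_1,
\end{equation}
with $N_0=-\mu(1-\psi)v-\psi g(u)v$ and $N_1=e^{\lambda\xi}F_\eps(u)$. Moreover,
\begin{equation}\label{eq:basic}
|v|\le Me^{\lambda\xi},\qquad|u|\le\eps\iff|v|\le e^{\lambda(\xi-L)},\qquad|N_0|+|N_1|\le C\big(|u|+\mathbf 1_{\{|u|\le\eps\}}\big)|v|.
\end{equation}

We recall some standard facts on finite time intervals $[0,T]$. The $j$-th derivative of the kernel of $e^{t\cL}$ is bounded by $C_Tt^{-(1+j)/2m}\exp[-c_T(|\xi|^{2m}/t)^{1/(2m-1)}]$ \cite{Eid}. Hence, $e^{t\cL}\partial_\xi^j$ has norm at most $C_Tt^{-j/2m}$ on $L^2$, on $L_1^1:=L^1((1+|\xi|)d\xi)$, and on $L^\infty$ with the weight $(1+d)^{-1/2}$. By \eqref{eq:basic}, Equation~\eqref{eq:v} can be read as a linear equation with bounded coefficients. Duhamel's formula and the singular Gr\"onwall inequality \cite[Section~7.1]{Hen} then show that $v(t)$ is bounded in $L^2\cap L_1^1$ on $[0,T]$, and that
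\begin{equation}\label{eq:smooth}
\|v(t+1)\|_\infty\le C\|v(t)\|.
\end{equation}
Also, $v\in C([0,T];L^2)\cap L^2(0,T;H^m)$, which justifies the energy identities below.

If $\bar v$ is a solution for $\eps=0$, then the terms $N_0$ and $N_1$ for $v$ and for $\bar v$ differ by at most $C|v-\bar v|+C\min\{|\bar v|,\eps e^{\lambda\xi}\}$. By dominated convergence, we obtain, for $\mathcal Y=L^2$ or $\mathcal Y=L^1_1$,
\begin{equation}\label{eq:cont}
\sup_{t\le T}\|v(t)-\bar v(t)\|_{\mathcal Y}\le C_T\|v(0)-\bar v(0)\|_{\mathcal Y}+o(1)\qquad\text{as }\eps\to0,
\end{equation}
where the last term is absent if $\eps=0$.

\subsection{Dynamics near the wake (``Outer region")}

Let $Q(\partial_\xi)=\prod_{q\in\cQ}(\partial_\xi-iq)$. By (H1), the non-negative polynomial $-\Re\Lambda$ has degree $2m$, and its real zeros are double and form the set $\cQ$. Therefore,
\begin{equation}\label{eq:E}
E(w)\asymp\|Q(\partial_\xi)w\|^2_{H^{m-|\cQ|}}.
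\end{equation}
We define the envelope of a $\K$-valued function $w\in H^m$ as $A=e^{-iq_*\xi}w$ if $|\cQ|=1$, and as $A=\frac12e^{-iq_*\xi}(w+w'/(iq_*))$ if $|\cQ|=2$. In both cases, $w=\cR(e^{iq_*\xi}A)$, and $A'$ is a constant multiple of $e^{-iq_*\xi}Q(\partial_\xi)w$. For every interval $J$ of unit length, we hence have
\begin{equation}\label{eq:env}
\|A'\|^2\le CE(w)\qquad\text{and}\qquad\sup_J|A|^2\le C\int_J|w|^2d\xi+CE(w).
\end{equation}
The second bound holds because $A$ varies by at most $\|A'\|$ on $J$, while $\int_J|\cR(ze^{iq_*\xi})|^2d\xi\ge c|z|^2$ for $z\in\C$.

The next lemma turns boundedness of the wake into a boundary condition.

\begin{lem}\label{lem:outer}
Let $w\in H^m$ satisfy $|w|\le M'e^{\lambda\xi}$, let $\cF\ge E(w)$ be positive, and set $\xi_0=\frac1{2\lambda}\ln\cF$. Then, with $C$ depending on $M'$,
\[
|A(\xi)|^2\le C\cF\,(1+|\xi-\xi_0|)\qquad\text{and}\qquad\int e^{-\lambda\xi/2}|w|^{5/2}d\xi\le C\cF.
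\]
In particular, $\int e^{2\lambda x}|u|^3dx\le CE(e^{\lambda x}u)$ for all $u$ as in (H3).
\end{lem}

\begin{proof}
By \eqref{eq:env} with $J=[\xi_0-1,\xi_0]$, we have $|A(\xi_0)|^2\le C\cF$, and the first bound follows from $\|A'\|^2\le C\cF$. The integral over $\{\xi\le\xi_0\}$ is at most $Ce^{2\lambda\xi_0}=C\cF$. By the first bound, the integral over $\{\xi\ge\xi_0\}$ is at most $C\cF^{5/4}e^{-\lambda\xi_0/2}=C\cF$. For the last claim, we take $w=e^{\lambda x}u$ and use $|u|^3\le C|u|^{5/2}$.
\end{proof}

\subsection{Modes and profiles}

We fix a smooth function $\zeta_0:\R\to[0,1]$ that vanishes for $\xi\le0$ and equals $1$ for $\xi\ge1$. For $n\ge1$, we set
\[
\zeta(\xi)=\zeta_0(\xi)\zeta_0(L-\xi),\qquad\kappa_n=\frac{n\pi}L,\qquad\Lambda_n=i\omega_*-D\kappa_n^2,\qquad\phi_n=\zeta\,e^{iq_*\xi}\sin(\kappa_n\xi).
\]
The functions
\[
\Xi_n(t,\xi)=\frac1{2i}\Big(e^{\Lambda(q_*+\kappa_n)t+i(q_*+\kappa_n)\xi}-e^{\Lambda(q_*-\kappa_n)t+i(q_*-\kappa_n)\xi}\Big)
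\]
solve $\Xi_t=\cL\Xi$ exactly, with $\zeta\Xi_n(0,\cdot)=\phi_n$. Note that $|\sin(\kappa_n\xi)|\le\kappa_nd(\xi)$. By (H1), there are constants $B$ and $K_0\in(0,1]$, with $K_0\le|q_*|$ if $|\cQ|=2$, such that
\begin{equation}\label{eq:Xi}
\big|\Xi_n-e^{\Lambda_nt+iq_*\xi}\sin(\kappa_n\xi)\big|\le C\kappa_n^3t\,e^{-c\kappa_n^2t}\qquad\text{and}\qquad|\partial_\xi^j\Xi_n|\le\tfrac12B\kappa_ne^{-c\kappa_n^2t}(1+d)
\end{equation}
for $\kappa_n\le K_0$, $t\ge0$, and $0\le j\le2m$. Replacing $\Lambda$ with $\overline\Lambda$, we obtain solutions $\Xi_n^*$ of $\Xi^*_t=\cL^*\Xi^*$ that satisfy \eqref{eq:Xi} with $\overline{\Lambda_n}$ in place of $\Lambda_n$.

A \emph{profile} is a function $\Phi=\zeta\widetilde\Phi$, where $\widetilde\Phi$ is a $\K$-valued solution of $\widetilde\Phi_t=\cL\widetilde\Phi$ on some time interval, with
\[
|\partial_\xi^j\widetilde\Phi|\le2B\iota\,(1+d)\qquad\text{for }0\le j\le2m.
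\]
Here, $\iota\in\{0,1\}$, and $\iota=0$ corresponds to the zero profile. We fix $\delta_0\in(0,1)$ with $\psi(2\delta_0)<1$. Given a profile, we define
\[
w=v-\Phi,\qquad Z=\int_{\{|u|\le\delta_0\eps\}}|v|^2d\xi,\qquad\cE=E(w)+Z+\iota,\qquad\Theta=\cE^{4/9}+\cE^{2/3}.
\]
Then, $|w|\le Ce^{\lambda\xi}$, and $w=v$ outside of $[0,L]$. Moreover,
\begin{equation}\label{eq:w}
w_t=\cL w+N+[\cL,\zeta]\widetilde\Phi,
\end{equation}
where the commutator term is bounded by $C\iota$ and supported in $\{d\le1\}$.

\subsection{Dynamics near the cut-off (``Inner region")}

We now show that the cut-off provides a second boundary condition, and that $N$ acts only near the two boundaries. We fix a time at which $0<\cE<\infty$; if $\cE=0$, then $v=0$, and there is nothing to prove. Let $\ell=1+|\ln\cE|$, and let $A$ be the envelope of $w$.

\begin{lem}\label{lem:inner}
There holds
\begin{equation}\label{eq:conf}
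|A(\xi)|^2\le C\cE\,(\ell+d(\xi))\qquad\text{and}\qquad\int(1-\zeta)^2|w|^2d\xi\le C\cE\ell^2.
\end{equation}
Moreover, $|\langle N,\phi\rangle|\le C\Theta$ for every $\phi\in C^1$ that is supported in $[0,L]$ and satisfies $|\phi|+|\phi'|\le1+d$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:outer}, with $\cF=\cE$, gives $|A|^2\le C\cE(\ell+|\xi|)$. Let $\xi_1$ be the smallest point in $[L,\infty)$ such that $|u|\le\delta_0\eps$ on $[\xi_1,\infty)$; it exists because $v$ is bounded. Then, $\int_{\xi_1}^\infty|w|^2\le Z$, and \eqref{eq:env} yields $|A(\xi_1)|^2\le C\cE$. If $\xi_1>L$, then
\[
\delta_0e^{\lambda(\xi_1-L)}=|w(\xi_1)|\le C\sqrt\cE.
\]
In either case, $\xi_1-L\le C\ell$. Hence, $|A|^2\le C\cE(\ell+|\xi-L|)$, which completes the first bound in \eqref{eq:conf}.

The integral of $|w|^2$ over $\{\xi\le\xi_0\}\cup\{\xi\ge\xi_1\}$ is at most $C\cE$. On the remainder of the support of $1-\zeta$, we have $d\le C\ell$. The second bound therefore follows from the first.

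Since $\iota\le\sqrt\cE$, we also have $|v|\le C\sqrt\cE(\ell+d)$. By \eqref{eq:basic},
\[
|N_0|+|N_1|\le Ce^{-\lambda\xi/10}|v|^{11/10}+Ce^{-\lambda(L-\xi)/10}|v|^{9/10}.
\]
Moving the derivative from $N_1$ to $\phi$ and integrating over $[0,L]$, we find $|\langle N,\phi\rangle|\le C(\cE^{11/20}+\cE^{9/20})\ell^2$. That expression is bounded by $C\Theta$, as $\frac49<\frac9{20}<\frac{11}{20}<\frac23$.
\end{proof}

\subsection{Dynamics in the leading edge}

The three lemmas in this subsection control, respectively, the norm of $w$, its low modes, and its high modes. They hold in any frame and for any profile.

\begin{lem}\label{lem:energy}
For almost all $t$, there holds $\frac{d}{dt}\|w\|^2\le-c\,\cE+C\iota$.
\end{lem}

\begin{proof}
By \eqref{eq:w} and Lemma~\ref{lem:inner},
\[
\frac12\frac d{dt}\|w\|^2=-E(w)+\Re\langle N,v\rangle-\Re\langle N,\Phi\rangle+\Re\langle[\cL,\zeta]\widetilde\Phi,w\rangle\le-E(w)+\Re\langle N,v\rangle+C\iota\Theta.
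\]
An integration by parts in the advection term gives
\[
\Re\langle N,v\rangle=-\mu\int(1-\psi)|v|^2d\xi+\int e^{2\lambda\xi}\Big[2\lambda\int_0^uzh(z)\psi\Big(\frac{|z|}\eps\Big)dz-\psi\Re g(u)|u|^2\Big]d\xi.
\]
The first term is at most $-cZ$. The square bracket differs from $W(u)$ by at most $C\min\{|u|,\eps\}^3\le C\sqrt\eps\,|u|^{5/2}$. By Lemma~\ref{lem:outer}, that difference contributes at most $C\sqrt\eps\,(E(w)+\iota)$. We claim that
\begin{equation}\label{eq:H3w}
\int e^{2\lambda\xi}W(u)\,d\xi\le\Big(1-\frac\delta2\Big)E(w)+C\iota.
\end{equation}
The lemma then follows from Young's inequality, since $\Theta\le2\cE^{2/3}$ when $\iota=1$.

For $\iota=0$, \eqref{eq:H3w} follows from (H3). For $\iota=1$, we set $\cF=E(w)+1$ and $y=C_1(1+\ln\cF)$, with $C_1$ a large constant, and we define
\[
\Phi_y=(1-\zeta_0(\cdot-y))\Phi\qquad\text{and}\qquad u_y=e^{-\lambda\xi}(w+\Phi_y).
\]
Then, $u_y=u$ for $\xi\le y$, and $|u_y|\le M+1$ everywhere. For $\xi\ge y$, Lemma~\ref{lem:outer} gives $|w|+|\Phi|\le C\sqrt\cF(1+\xi)$. As $|W(u)|\le C|u|^3$, the integrals of $e^{2\lambda\xi}W(u)$ and $e^{2\lambda\xi}W(u_y)$ differ by at most $C\cF^{3/2}e^{-\lambda y/2}\le C$. Finally, $E(\Phi_y)\le C\|\Phi_y\|_{H^m}^2\le Cy^3$. Applying (H3) to $u_y$, we can hence bound the left-hand side in \eqref{eq:H3w} by $(1-\delta)\big(E(w)^{1/2}+Cy^{3/2}\big)^2+C$. Since $y$ is logarithmic in $\cF$, the claim follows.
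\end{proof}

We write $b_n(t)=\langle w(t),\phi_n\rangle$. By Bessel's inequality, $\sum_n|b_n|^2\le\frac L2\|w\|^2$.

\begin{lem}\label{lem:modes}
For $\kappa_n\le K_0$, $t_0\le t$, and $T=t-t_0$,
\[
\big|b_n(t)-e^{\Lambda_nT}b_n(t_0)\big|\le C\kappa_n^3Te^{-c\kappa_n^2T}\|w(t_0)\|_{L^1(0,L)}+C\kappa_n\int_{t_0}^te^{-c\kappa_n^2(t-r)}\Theta(r)\,dr.
\]
\end{lem}

\begin{proof}
With $\Xi^*=\Xi_n^*(t-r,\cdot)$, Equation~\eqref{eq:w} implies
\[
\frac d{dr}\langle w(r),\zeta\Xi^*\rangle=\langle w,[\cL^*,\zeta]\Xi^*\rangle+\langle N+[\cL,\zeta]\widetilde\Phi,\zeta\Xi^*\rangle.
\]
By \eqref{eq:Xi} and Lemma~\ref{lem:inner}, the right-hand side is bounded by $C\kappa_ne^{-c\kappa_n^2(t-r)}\Theta(r)$. We integrate from $t_0$ to $t$, and we apply the first estimate in \eqref{eq:Xi} at $r=t_0$.
\end{proof}

\begin{lem}\label{lem:proj}
For $\kappa_1\le K\le K_0$, the function $\Pi_Kw:=\frac2L\sum_{\kappa_n\le K}\cR(b_n\phi_n)$ satisfies
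\[
\|\Pi_Kw\|^2\le\frac CL\sum_{\kappa_n\le K}|b_n|^2\qquad\text{and}\qquad\|w-\Pi_Kw\|^2\le C\big(K^{-2}\cE+\Theta^2\big).
\]
\end{lem}

\begin{proof}
The first bound follows from the orthogonality of the sines on $[0,L]$. For the second, let
\[
A_n=\int_0^LA\sin(\kappa_n\xi)\,d\xi=\frac1{\kappa_n}\Big(A(0)-(-1)^nA(L)+\int_0^LA'\cos(\kappa_n\xi)\,d\xi\Big).
\]
Then, \eqref{eq:env}, \eqref{eq:conf}, and Bessel's inequality give $\frac1L\sum_{\kappa_n>K}|A_n|^2\le C(K^{-1}\cE\ell+K^{-2}\cE)$. Next,
\[
b_n-A_n=\int_0^L(\zeta-1)A\sin(\kappa_n\xi)\,d\xi+(|\cQ|-1)\int_0^L\zeta\overline Ae^{-2iq_*\xi}\sin(\kappa_n\xi)\,d\xi.
\]
If $|\cQ|=2$, we write the last sine in terms of exponentials and integrate by parts, noting that $|2q_*\pm\kappa_n|\ge|q_*|$. As the functions $e^{\pm i\kappa_n\xi}$ are orthogonal on $[0,2L]$, we obtain
\[
\frac1L\sum_{\kappa_n\le K}|b_n-A_n|^2\le C\|(1-\zeta)A\|^2_{L^2(0,L)}+C\|(\zeta A)'\|^2\le C\cE\ell.
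\]
Finally, $w-\Pi_Kw=(1-\zeta)w+\zeta\,\cR\big[e^{iq_*\xi}\big(A-\frac2L\sum_{\kappa_n\le K}b_n\sin(\kappa_n\xi)\big)\big]$. The result follows from Parseval's identity, \eqref{eq:conf}, and the inequalities $K^{-1}\ell\le K^{-2}+\ell^2$ and $\cE\ell^2\le C\Theta^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first show that the fundamental mode, once present, dominates for all times and determines the speed. Then, we prove the pointwise estimate \eqref{eq:shape}. Finally, we show that generic initial data excite that mode.

\subsection{Persistence of the fundamental mode}

For $a\in\C$, let $\Phi_a=\kappa_1^{-1}\cR(a\phi_1)$. We measure the amplitude of the fundamental mode and the size of the remainder by
\[
a^s(t)=\frac{2\kappa_1}L\langle v^s(t),\phi_1\rangle\qquad\text{and}\qquad\rho^s(t)=L^{-3/2}\|v^s(t)-\Phi_{a^s(t)}\|.
\]
If $\K=\R$ and $q_*=0$, then $a^s$, $b_n$, and $\Xi_n$ are real. In all cases, $\|\Phi_a\|\le C|a|L^{3/2}$ and $|a^s|+\rho^s\asymp L^{-3/2}\|v^s\|$. Moreover,
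\begin{equation}\label{eq:gram}
\frac{2\kappa_1}L\langle\Phi_a,\phi_1\rangle=a+\cO(|a|/L),
\end{equation}
where the oscillatory term that occurs for $|\cQ|=2$ is estimated by an integration by parts.

Since $\|(\zeta\sin(\kappa_1\xi))'\|\le CL^{-1/2}$, we have $\|\phi_1(\cdot+\sigma)-e^{iq_*\sigma}\phi_1\|\le C|\sigma|L^{-1/2}$ for all $\sigma\in\R$. Therefore, a change of frame has the effect
\begin{equation}\label{eq:shift}
\big|a^{s+\sigma}-e^{(iq_*-\lambda)\sigma}a^s\big|+\big|\rho^{s+\sigma}-e^{-\lambda\sigma}\rho^s\big|\le Ce^{-\lambda\sigma}\frac{|\sigma|}L\big(|a^s|+\rho^s\big).
\end{equation}

\begin{prop}\label{prop:step}
Let $1\le\beta<4$. There are $\tau\ge1$ and $C_\beta$ such that the following holds for small $\eps$, with $\gamma=e^{-\pi^2\tau\Re D}$. Suppose that $a_0=a^s(t_0)$ and $\rho_0=\rho^s(t_0)$ satisfy $|a_0|\le1$ and $\rho_0\le1$. Then, at $t_1=t_0+\tau L^2$,
\[
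\big|a^s(t_1)-e^{\Lambda_1\tau L^2}a_0\big|\le C_\beta\eta\qquad\text{and}\qquad\rho^s(t_1)\le\tfrac14\gamma^\beta\rho_0+C_\beta L^{-1/2},
\]
where $\eta=L^{-1}(1+L\rho_0^2)^{2/3}\le L^{-1}+L^{-1/3}\rho_0$.
\end{prop}

\begin{proof}
We use the profile
\begin{equation}\label{eq:Phi}
\Phi(t)=\kappa_1^{-1}\zeta\,\cR\big(a_0\Xi_1(t-t_0,\cdot)\big),
\end{equation}
with $\iota=1$. Then, $\Phi(t_0)=\Phi_{a_0}$, and \eqref{eq:Xi} gives
\begin{equation}\label{eq:Phiclose}
\big|\Phi(t)-\Phi_{a_0e^{\Lambda_1(t-t_0)}}\big|\le C\mathbf 1_{[0,L]}.
\end{equation}
By Lemma~\ref{lem:energy},
\begin{equation}\label{eq:budget}
\|w(t)\|^2+\int_{t_0}^t\cE\,dr\le C\big(L^3\rho_0^2+t-t_0\big)\qquad\text{for }t\ge t_0.
\end{equation}
Let $n_0$ be a large integer, and let $C'$ denote constants that may depend on $\tau$ and $n_0$. H\"older's inequality gives $\int_{t_0}^{t_1}\Theta\,dr\le C'L^3\eta$. Also, $\|w(t_0)\|_{L^1(0,L)}\le L^2$. Hence, Lemma~\ref{lem:modes} implies
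\begin{equation}\label{eq:bn}
\big|b_n(t)-e^{\Lambda_n(t-t_0)}b_n(t_0)\big|\le C'L^2\eta\qquad\text{for }n\le n_0\text{ and }t\in[t_0,t_1].
\end{equation}
By \eqref{eq:gram}, $|b_1(t_0)|\le CL$, and so $|b_1(t)|\le C'L^2\eta$. Together with \eqref{eq:gram} and \eqref{eq:Phiclose}, that proves the first estimate.

By \eqref{eq:budget}, there is $t'\in[t_1-L^2,t_1]$ with $\cE(t')\le C(L\rho_0^2+\tau)$. For $n\ge2$, we have $|e^{\Lambda_n(t'-t_0)}|\le C\gamma^4$. We apply Lemma~\ref{lem:proj} at $t'$, with $K=\kappa_{n_0}$, and use \eqref{eq:bn} and Bessel's inequality to find
\[
L^{-3/2}\|w(t')\|\le C\big(\gamma^4+n_0^{-1}\big)\rho_0+C'\big(L^{-1/2}+\eta\big).
\]
By Lemma~\ref{lem:energy}, the same bound holds for $L^{-3/2}\|w(t_1)\|$. By \eqref{eq:Phiclose} and the first estimate, it then holds for $\rho^s(t_1)$. We now choose $\tau$ so that $C\gamma^4\le\gamma^\beta/12$, then $n_0$ so that $C/n_0\le\gamma^\beta/12$, and finally $\eps$ so that $C'L^{-1/3}\le\gamma^\beta/12$.
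\end{proof}

\subsection{Leading-order asymptotics of $\Delta c$ and $\Delta\omega$}

In this subsection and the next, $\tau$ and $\gamma$ are those of Proposition~\ref{prop:step} for $\beta=1$.

\begin{prop}\label{prop:iter}
Let $\vartheta\in(0,1]$ and $\eps<\eps_0(\vartheta)$. Suppose that $\vartheta\le|a^s|\le1$ and $\rho^s\le1$ at some time and in some frame. Then, there are times $t_j=t_0+j\tau L^2$, frames $s_j$, and phases $\varphi_j\in\R$ such that, for all large $j$,
\[
a^{s_j}(t_j)=e^{i\varphi_j},\qquad\rho^{s_j}(t_j)\le CL^{-1/2},
\]
and
\begin{equation}\label{eq:incr}
\frac{s_{j+1}-s_j}{\tau L^2}=-\Delta c+\cO(L^{-3}),\qquad\frac{\varphi_{j+1}-\varphi_j}{\tau L^2}=\omega_*-\Delta\omega+\cO(L^{-3}).
\end{equation}
The constants do not depend on $\vartheta$.
\end{prop}

\begin{proof}
Let $t_0$ be the given time, and set $\sigma_*=\lambda^{-1}\ln\gamma=-\tau L^2\Delta c$. For $|\sigma-\sigma_*|\le1$, Proposition~\ref{prop:step} and \eqref{eq:shift} give
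\begin{equation}\label{eq:rec}
a^{s+\sigma}(t_1)=e^{(iq_*-\lambda)\sigma+\Lambda_1\tau L^2}a_0+\cO(\eta),
\end{equation}
with $\eta\le2L^{-1/3}$. The exponential has modulus $e^{-\lambda(\sigma-\sigma_*)}$. By continuity, there is $\sigma=\sigma_*+\cO(\eta/\vartheta)$ such that $|a^{s+\sigma}(t_1)|=|a_0|$. For that $\sigma$, we have $e^{-\lambda\sigma}\le2/\gamma$, and therefore
\[
\rho^{s+\sigma}(t_1)\le\tfrac12\rho_0+CL^{-1/2}\le1.
\]
The step can thus be repeated indefinitely, and $\rho\le3CL^{-1/2}$ holds after finitely many steps.

At that point, \eqref{eq:shift} provides a frame in which $|a|=1$ and $\rho\le1$. We restart the iteration from there, with $\vartheta=1$. For large $j$, we again have $\rho\le3CL^{-1/2}$, whence $\eta\le C/L$. It follows that $s_{j+1}-s_j=\sigma_*+\cO(1/L)$. By \eqref{eq:rec}, the phases can be chosen so that
\[
\varphi_{j+1}-\varphi_j=q_*\sigma_*+\tau L^2\Im\Lambda_1+\cO(1/L).
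\]
Since $\kappa_1^2\Im D+q_*\Delta c=\Delta\omega$, we obtain \eqref{eq:incr}.
\end{proof}

\subsection{The leading edge at all times}

So far, the remainder is controlled only in $L^2$, and its energy only on average over times of order $L^2$. Such bounds do not locate the front at a given instant. We now shorten the averaging window to order one.

\begin{prop}\label{prop:point}
Under the assumptions of Proposition~\ref{prop:iter}, the solution satisfies \eqref{eq:law} and \eqref{eq:shape}.
\end{prop}

\begin{proof}
We fix a large $j$ and a time $t^*\in[t_j+L^2,t_{j+1}+L^2]$. We work in the frame $s_j$, with the profile \eqref{eq:Phi} started at $t_j$. By \eqref{eq:budget}, $\|w\|\le CL$ on $[t^*-L^2,t^*]$, and the integral of $\cE$ over that interval is at most $CL^2$. Define
\[
e(R)=\frac1{R^2}\int_{t^*-R^2}^{t^*}\cE\,dr\qquad\text{for }R\in\{L,L/2,L/4,\dots\}.
\]

\emph{Step 1: There are constants $H$ and $R_0$ such that $e(R)\le H$ for all $R\ge R_0$.} If $H$ is large, the claim holds for $R=L$ and $R=L/2$. Let $R_0\le R\le L/4$, and assume it for all larger dyadic scales. Set $K=n_0/R$, with $n_0\ge\pi$. The constants $C$ in this step do not depend on $n_0$, $H$, or $R_0$.

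There is $t'\in[t^*-4R^2,t^*-2R^2]$ with $\cE(t')\le2H$. As $\Theta\le2\cE$, the induction hypothesis gives $\int_{t'-r}^{t'}\Theta\le CH(r+R^2)$ whenever $t'-r\ge t^*-L^2$. We apply Lemma~\ref{lem:modes} on $[t^*-L^2,t']$, which has length at least $\frac34L^2$, to find
\[
|b_n(t')|\le CL^{3/2}e^{-cn^2}+\frac{CHn_0^2}{\kappa_n}\qquad\text{for }\kappa_n\le K.
\]
There are at most $KL/\pi$ such modes. Hence, the coefficients $z_n=\frac2Lb_n(t')$ satisfy
\begin{equation}\label{eq:zn}
\sum_{\kappa_n\le K}\kappa_n|z_n|\le CL^{-1/2}+CHn_0^2K\le1\qquad\text{and}\qquad L\sum_{\kappa_n\le K}\kappa_n^2|z_n|^2\le C+CH^2n_0^4K\le C+1,
\end{equation}
provided $R_0$ is large in dependence on $n_0$ and $H$. For $t\ge t'$, we define
\[
\Psi(t)=\zeta\sum_{\kappa_n\le K}\cR\big(z_n\Xi_n(t-t',\cdot)\big).
\]
Then, $\Psi(t')=\Pi_Kw(t')$, and $\Phi+\Psi$ is a profile by \eqref{eq:Xi} and \eqref{eq:zn}.

Moreover, $E(\Psi(t))\le C$, as we see from \eqref{eq:E}. The terms in which a derivative falls on $\zeta$ are controlled by the first sum in \eqref{eq:zn}. The remaining terms are controlled by the second sum, since $|Q(i(q_*\pm\kappa_n))|\le C\kappa_n$ and the functions $e^{\pm i\kappa_n\xi}$ are orthogonal on $[0,2L]$.

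The quantity $\cE'$ associated with the profile $\Phi+\Psi$ therefore satisfies $\cE\le2\cE'+C$. Applying Lemma~\ref{lem:energy} to that profile, and then Lemma~\ref{lem:proj} to $w(t')$, we obtain
\[
R^2e(R)\le C\|w(t')-\Pi_Kw(t')\|^2+CR^2\le C_2\big(R^2n_0^{-2}H+H^2+R^2\big).
\]
We choose $n_0^2\ge3C_2$, then $H\ge3C_2$, and finally $R_0$ so large that also $R_0^2\ge3C_2H$ and $n_0/R_0\le K_0$. Then, $e(R)\le H$, which closes the induction.

\emph{Step 2: Pointwise bounds.} By Step 1, there is $t'\in[t^*-4R_0^2,t^*]$ with $\cE(t')\le H$. By \eqref{eq:conf}, $|w(t')|\le C\sqrt{1+d}$. Next, we note that
\[
|N_0|+|N_1|\le C(|w|+1).
\]
Outside of $[0,L]$, that follows from $v=w$. On $[0,L]$, it follows from \eqref{eq:basic} and the estimates $|u||v|\le M|w|+e^{-\lambda\xi}(|w|+|\Phi|)|\Phi|$ and $|v|\mathbf 1_{\{|u|\le\eps\}}\le1$. Duhamel's formula for \eqref{eq:w} and Gr\"onwall's inequality, in $L^\infty$ with the weight $(1+d)^{-1/2}$, now give $|w(t^*)|\le C\sqrt{1+d}$. With \eqref{eq:Phiclose}, we conclude that
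\begin{equation}\label{eq:vj}
v^{s_j}(t^*,\xi)=\mathbf 1_{[0,L]}\frac{\sin(\kappa_1\xi)}{\kappa_1}\,\cR\big(e^{i\varphi_j+\Lambda_1(t^*-t_j)+iq_*\xi}\big)+\cO\big(\sqrt{1+d}\big).
\end{equation}

\emph{Step 3: Interpolation.} Let $s(t)$ and $\varphi(t)$ interpolate the values $s_j$ and $\varphi_j$ linearly, and set $X(t)=c_*t+s(t)$. Then, \eqref{eq:law} is a restatement of \eqref{eq:incr}. The shift $\sigma=s(t^*)-s_j$ is bounded, and \eqref{eq:incr} gives
\[
e^{(iq_*-\lambda)\sigma+i\varphi_j+\Lambda_1(t^*-t_j)}=e^{i\varphi(t^*)}+\cO(1/L).
\]
The function $\mathbf 1_{[0,L]}\kappa_1^{-1}\sin(\kappa_1\xi)$ is bounded by $L$ and has Lipschitz constant $1$. Hence, passing to the frame $s(t^*)$ in \eqref{eq:vj} yields \eqref{eq:shape}.
\end{proof}

\subsection{Generic initial data}

It remains to verify the assumptions of Proposition~\ref{prop:iter} for initial data that do not depend on $\eps$. In this subsection, we use the zero profile, so that $w=v$, in a fixed frame in which $\|v(0)\|<1$. We set $S=1+\|v(0)\|_{L^1_1}$.

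\begin{lem}\label{lem:decay}
For $1\le T\le L^2$, there holds
\[
\|v(T)\|\le CST^{-3/4},\qquad\int_T^{L^2}\Theta\,dt\le CST^{-1/9},\qquad\text{and}\qquad\int_0^{L^2}\Theta\,dt\le CS^{20/27}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:energy}, $Y(t)=\|v(t)\|^2$ is non-increasing, and $\int_t^\infty\cE\le CY(t)$. In particular, $G=S+\int_0^{L^2}\Theta\,dt$ is finite. Since $|b_n(0)|\le\kappa_nS$, Lemma~\ref{lem:modes} gives $|b_n(t)|\le C\kappa_nG$ for $\kappa_n\le K_0$ and $t\le L^2$.

Let $n_0\ge\pi$, and let $(n_0/K_0)^2\le t\le L^2/2$. We choose $t'\in[t,2t]$ with $\cE(t')\le CY(t)/t$, and we apply Lemma~\ref{lem:proj} with $K=n_0t^{-1/2}$:
\[
Y(2t)\le Y(t')\le Cn_0^3G^2t^{-3/2}+Cn_0^{-2}Y(t)+C\big(Y(t)/t\big)^{8/9}.
\]
We fix $n_0$ large and use Young's inequality on the last term, which gives $Y(2t)\le\frac18Y(t)+CG^2t^{-3/2}$. As $Y\le1\le G$, iteration yields $Y(t)\le CG^2t^{-3/2}$ on $[1,L^2]$. By H\"older's inequality,
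\[
\int_t^{2t}\Theta\,dr\le Ct\big(Y(t)/t\big)^{4/9}\le C\min\big\{t^{5/9},G^{8/9}t^{-1/9}\big\}\qquad\text{for }1\le t\le L^2.
\]
Also, $\int_0^1\Theta\,dt\le C$. Summing over dyadic intervals, we find $\int_0^{L^2}\Theta\,dt\le CG^{20/27}$. Hence, $G\le S+CG^{20/27}$, which implies $G\le CS$ and all three claims.
\end{proof}

By Lemma~\ref{lem:modes}, we have, for $0\le T\le t\le L^2$,
\begin{equation}\label{eq:b1}
\kappa_1^{-1}\big|b_1(t)-e^{\Lambda_1(t-T)}b_1(T)\big|\le C\kappa_1^2t\,\|v(T)\|_{L^1}+C\int_T^t\Theta\,dr.
\end{equation}
Let $\bar v$ be the solution for $\eps=0$ with the same initial datum, and define its first moment
\[
I(t)=e^{-i\omega_*t}\big\langle\bar v(t),\zeta_0\xi e^{iq_*\xi}\big\rangle.
\]
For fixed $t$, \eqref{eq:cont} shows that $\kappa_1^{-1}b_1(t)\to e^{i\omega_*t}I(t)$ as $\eps\to0$. Passing to the limit in \eqref{eq:b1} and using Lemma~\ref{lem:decay}, we conclude that $I_\infty=\lim_{t\to\infty}I(t)$ exists, with
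\begin{equation}\label{eq:I}
|I_\infty-I(T)|\le CST^{-1/9}\quad\text{for }T\ge1\qquad\text{and}\qquad|I_\infty-I(0)|\le CS^{20/27}.
\end{equation}
We define $\mathcal U$ as the set of $u_0\in\mathcal B$ for which $I_\infty\neq0$ in some frame with $\|v(0)\|<1$. Clearly, $\mathcal U$ does not depend on $\psi$.

\begin{prop}\label{prop:generic}
The set $\mathcal U$ is open and dense in $\mathcal B$, and it contains the small data described in Theorem~\ref{thm:main}.
\end{prop}

\begin{proof}
In a fixed frame, $I(T)$ is continuous in $u_0$ by \eqref{eq:cont}. By \eqref{eq:I}, so is $I_\infty$. Hence, $\mathcal U$ is open.

To show density, let $u_0\in\mathcal B$, and fix a frame with $\|v(0)\|<1$. Let $\chi\in C_c^\infty(1,2)$ be real, with $\int\xi\chi\,d\xi=1$. For small $z>0$ and large $R$, we add $zR^{-2}\chi(\xi/R)\cR(e^{iq_*\xi})$ to $v(0)$. That perturbation is of size $\cO(z)$ in $\mathcal B$, uniformly in $R$. As $R\to\infty$, it tends to zero in $L^2$, while it changes $I(0)$ by $z+o(1)$. Now, $\Lambda'(q_*)=0$ implies that $\xi e^{iq_*\xi}$ is annihilated by $\cL^*+i\omega_*$. Therefore,
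\[
I(T)-I(0)=\int_0^Te^{-i\omega_*t}\Big(\big\langle\bar v,[\cL^*,\zeta_0]\xi e^{iq_*\xi}\big\rangle+\big\langle N,\zeta_0\xi e^{iq_*\xi}\big\rangle\Big)dt.
\]
The commutator term has compact support. For $\eps=0$, the terms $N_0$ and $N_1$ for two solutions $\bar v_1$ and $\bar v_2$ differ by at most $Ce^{-\lambda\xi}(|\bar v_1|+|\bar v_2|)|\bar v_1-\bar v_2|$. Hence, the integrand is continuous with respect to $\bar v\in L^2$. By \eqref{eq:cont}, the perturbation changes $I(T)$ by $z+o(1)$ for each fixed $T$. Since \eqref{eq:I} is uniform in $R$, it changes $I_\infty$ by $z+o(1)$ as well. Thus, either $u_0$ or the perturbed datum lies in $\mathcal U$.

Finally, let $u_0=zp$ with $z\to0^+$, and choose the frame $s$ so that $\|v(0)\|=\frac12$. Then, $s\to-\infty$, and $v(0,\xi)$ is a fixed multiple of $e^{\lambda(\xi+s)}p(\xi+s)$. Consequently, $S=\cO(|s|)$, while $|I(0)|/|s|$ converges to a positive multiple of $|\int pe^{(\lambda-iq_*)x}dx|\ne0$. The second bound in \eqref{eq:I} gives $I_\infty\ne0$ for small $z$.
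\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u_0\in\mathcal U$. We choose $T\ge1$ so that $|I(T)|\ge\frac34|I_\infty|$, and so that the last term in \eqref{eq:b1} is at most $\frac18|I_\infty|$; that is possible by Lemma~\ref{lem:decay}. By \eqref{eq:cont}, $\|v(T)\|_{L^1}$ is bounded as $\eps\to0$. We can hence choose $\delta_1\in(0,1]$, independent of $\eps$, such that the first term on the right-hand side in \eqref{eq:b1} is at most $\frac18|I_\infty|$ at $t_0=\delta_1L^2$, with $|e^{\Lambda_1t_0}|\ge\frac34$.

For small $\eps$, we then have $|b_1(t_0)|\ge\frac14\kappa_1|I_\infty|$. Combined with Lemma~\ref{lem:decay}, that gives
\[
c'L^{-3}\le|a^s(t_0)|\le|a^s(t_0)|+\rho^s(t_0)\le C'L^{-3},
\]
with $c',C'>0$ depending on $u_0$ but not on $\eps$. We apply \eqref{eq:shift} with $e^{-\lambda\sigma}=L^3/(2C')$, so that $|\sigma|=\cO(\ln L)$. In the new frame, $c'/(4C')\le|a|\le1$ and $\rho\le1$. Propositions~\ref{prop:point} and~\ref{prop:generic} complete the proof.
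\end{proof}

\subsection{Level sets and slower solutions}

\begin{proof}[Proof of Corollary~\ref{cor:level}]
We write $\xi=x-X(t)$. By \eqref{eq:shape}, $|u|\le C(1+d(\xi))e^{-\lambda\xi}$, which gives the upper bounds on $X_\theta$ and $X_\eps$. On $[0,L]$, we have $\frac L\pi\sin\frac{\pi\xi}L\ge\frac2\pi d(\xi)$. Also, $|\cR(e^{i(q_*\xi+\varphi)})|\ge1$ at some point of every interval of a fixed length. Hence, there is a constant $C_3$ such that $e^{\lambda\xi}|u|\ge1$ at some point of $[0,C_3]$ and at some point of $[L-C_3,L]$. The lower bounds follow, with $\theta_0=e^{-\lambda C_3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\tau$ and $\gamma$ be given by Proposition~\ref{prop:step} for the chosen $\beta$. We set $t_j=j\tau L^2$ and $s_j=s_0+j\beta\lambda^{-1}\ln\gamma$, with $s_0$ so large that $|a^{s_0}(0)|\le\frac14\gamma^\beta$ and $\rho^{s_0}(0)\le1$.

Suppose that $|a^{s_j}(t_j)|\le\frac14\gamma^\beta$ and $\rho^{s_j}(t_j)\le1$. By Proposition~\ref{prop:step} and \eqref{eq:shift}, both $|a^{s_{j+1}}(t_{j+1})|$ and $\rho^{s_{j+1}}(t_{j+1})$ are then at most $\frac14+o(1)\le1$. If $|a^{s_{j+1}}(t_{j+1})|>\frac14\gamma^\beta$ for some $j$, then Proposition~\ref{prop:point} applies, with $\vartheta=\frac14\gamma^\beta$.

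Otherwise, the two bounds hold for all $j$, and $\|v^{s_j}(t)\|\le CL^{3/2}$ for $t\ge t_j$ by Lemma~\ref{lem:energy}. By \eqref{eq:smooth},
\[
|u(t,x)|\le CL^{3/2}e^{-\lambda(x-c_*t-s_j)}\qquad\text{for }t\ge t_j+1.
\]
Since $s_j=s_0-\beta\Delta c\,t_j$, the second alternative follows.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that the Brunet-Derrida law requires neither a comparison principle nor a travelling front. The wake enters our proof only through the bound $|u|\le M$ and the inequality in (H3). The cut-off enters only through the fact that it absorbs at small amplitude. Each of the two fixes one end of the leading edge to within $\cO(1)$, which explains why the law is universal at order $(\ln\eps)^{-2}$, but not at the next order. The frequency shift $\Delta\omega$ has no counterpart for monotone fronts.

Some condition that excludes pushed propagation is necessary, as Theorem~\ref{thm:PPS} shows for $k\ge2$. We do not claim that (H3) is the optimal one. For the Burgers-FKPP equation, $W(u)=(\frac23k-1)u^3$, and so the simple criterion $W\le0$ holds for non-negative $u$ only if $k\le\frac32$, whereas the law is valid for all $k<2$. It would be interesting to find analogues of the other two regimes in Theorem~\ref{thm:PPS} for incoherent fronts.

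Several questions remain open. We have not shown that $X(t)/t$ converges, only that its limit points lie within $\cO(|\ln\eps|^{-3})$ of $c_*-\Delta c$. If the front lays down a stationary pattern without losing zeros, then the wavenumber of that pattern should be the ratio of frequency and speed, and \eqref{eq:law} would determine its shift; our estimates say nothing about the wake, however. The Kuramoto-Sivashinsky and Cahn-Hilliard equations, as well as general systems, are not covered. Finally, we have studied the deterministic cut-off only, and we make no claim about particle systems with pattern-forming fronts.

\appendix
\section{Proof of Corollary~\ref{cor:examples}}\label{app}

\emph{Assumption (H1).} For the Swift-Hohenberg equation, with $\lambda$, $q_*>0$, and $c_*$ as stated, we have $\mu=4\lambda^2+24\lambda^4$ and
\[
\Lambda(q)=-(q^2-q_*^2)^2+4i\lambda q(3q_*^2-q^2),\qquad\text{whence}\qquad D=4q_*^2+12i\lambda q_*.
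\]
For the complex Ginzburg-Landau equation, we take $\lambda=(1+\alpha^2)^{-1/2}$ and $q_*=\alpha\lambda$. Then,
\[
\Lambda(q)=i\alpha-(1+i\alpha)(q-q_*)^2,\qquad\text{whence}\qquad D=1+i\alpha.
\]
For the extended Fisher-Kolmogorov equation, we distinguish the two regimes identified in \cite{DvS}. If $\alpha<\frac1{12}$, we take $\lambda^2=(1-\sqrt{1-12\alpha})/(6\alpha)$, $c_*=2\lambda-4\alpha\lambda^3$, and $q_*=0$, which gives
\[
\Lambda(q)=-\sqrt{1-12\alpha}\,q^2-4i\alpha\lambda q^3-\alpha q^4.
\]
If $\alpha>\frac1{12}$, we take $\lambda^2=(1+\sqrt{7+24\alpha})/(24\alpha)$, $c_*=32\alpha\lambda^3-4\lambda$, and $q_*^2=(\sqrt{7+24\alpha}-3)/(8\alpha)$, which gives
\[
\Lambda(q)=-\alpha(q^2-q_*^2)^2+4i\alpha\lambda q(3q_*^2-q^2).
\]
In all cases, (H1) holds, and the stated values of $\Delta c$ and $\Delta\omega$ follow from \eqref{eq:shifts}.

\emph{Assumption (H2).} We use the standard uniformly local energy estimate, for $|k|,|\nu|\le1$. Let $\varrho(x)=\operatorname{sech}(x-y)$, with $y\in\R$. G\aa rding's inequality, applied to $\varrho^{1/2}u$, gives $\Re\int\varrho\,\overline uP(\partial_x)u\le C\int\varrho|u|^2$. The advection term contributes at most $C\int\varrho|u|^3$ after an integration by parts, and the cut-off changes the reaction term only where $|u|\le1$. Hence,
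\[
\frac12\frac d{dt}\int\varrho|u|^2dx\le\int\varrho\big(C+C|u|^3-|u|^4\big)dx\le C-\int\varrho|u|^2dx.
\]
The uniformly local $L^2$-norm of $u(t)$ is therefore bounded in terms of $M_0$. It follows that the uniformly local norms of $|u|^3$ in $L^1$ and of $|u|^2$ in $L^2$ are at most $C\|u\|_\infty$. Duhamel's formula and the kernel bounds now give, for $t_0<t\le t_0+1$,
\[
\|u(t)\|_\infty\le C(t-t_0)^{-1/4m}+C\int_{t_0}^t(t-r)^{-3/4m}\big(1+\|u(r)\|_\infty\big)dr.
\]
For $t_0=0$, the first term may be replaced with $CM_0$. The singular Gr\"onwall inequality yields $|u|\le M$, with $M$ independent of $\eps$, $\psi$, $k$, and $\nu$.

For Lipschitz $\psi$, global existence follows. For general $\psi$, we approximate by non-decreasing Lipschitz functions $\psi_j$. The corresponding solutions $u_j$ are locally equicontinuous for $t>0$. Along a subsequence, they converge locally uniformly, while $\psi_j(|u_j|/\eps)$ converges weakly-$*$ to an admissible selection. The limit is a solution.

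\emph{Assumption (H3).} If $k=\nu=0$, then $W(u)=-|u|^4\le0$ in all three equations. For the modified Swift-Hohenberg equation, $W(u)\le(|\nu|+\frac23\lambda|k|)|u|^3$, and (H3) follows from Lemma~\ref{lem:outer} when $|k|+|\nu|$ is small. \qed

\end{document}
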